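\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{times}

\newcommand{\T}{{\mathrm{\scriptscriptstyle T}}}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\Pr}{{\mathrm{pr}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Phom}{\mathcal{P}_n^{\mathrm{hom}}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\lel}{\lesssim_L}

\newtheorem{theorem}{Theorem}
\newtheorem{algo}{Algorithm}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{condition}{Condition}
\theoremstyle{definition}
\newtheorem{remark}{Comment}[section]

\title[Sharp sparsity thresholds for LAD inference]{Sharp Sparsity Thresholds for Uniform Inference in High-Dimensional LAD Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

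\begin{document}

\begin{abstract}
We determine how sparse a high-dimensional median regression must be to permit root-$n$ inference on one coefficient. With $p$ controls, $s$ of them relevant, Belloni, Chernozhukov and Kato obtained such inference when $s\log(p\vee n)=o(n^{1/3})$, the errors are homoscedastic, and an auxiliary regression is also sparse. We remove the last two assumptions and weaken the first to $s\log p=o(n^{2/5})$, for Lipschitz error densities. The exponent $2/5$ cannot be improved, even in a randomized experiment with a known design. Thus the threshold $n^{1/2}$ of mean regression fails for median regression. More generally, if the conditional error density has H\"older smoothness $\kappa>0$ and $p\geq s^{2+\nu}$ for some $\nu>0$, the minimax rate is $n^{-1/2}+(s\log p/n)^{(1+\gamma)/2}$, where $\gamma=\min\{\kappa,2\kappa/(2\kappa+1)\}$. Under homoscedasticity the threshold is $n^{1/2}$, and only one of the two regressions needs to meet it. The estimators run in polynomial time and also yield simultaneous confidence sets for more coefficients than observations.
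\end{abstract}

\maketitle

\section{Introduction}

Suppose we observe $n$ independent copies of a random vector $(y,d,x^\T)^\T$ satisfying
\begin{equation}\label{model}
y=d\alpha_0+x^\T\beta_0+\epsilon,\qquad \Pr(\epsilon\leq 0\mid d,x)=1/2 .
\end{equation}
The target is the coefficient $\alpha_0$ of the scalar regressor $d$. The vector $x$ collects $p$ controls, where $p$ may far exceed $n$, and at most $s$ entries of $\beta_0$ are non-zero. We ask how large $s$ may be if confidence intervals for $\alpha_0$ of length $O(n^{-1/2})$ are to be valid uniformly over the model.

Belloni, Chernozhukov and Kato \cite{BCK15} constructed such intervals for $\epsilon$ independent of $(d,x)$. They postulate an auxiliary equation
\begin{equation}\label{aux}
d=x^\T\theta_0+v,\qquad E(v\mid x)=0,
\end{equation}
with $\theta_0$ also $s$-sparse, and use an estimate of $v$ as an instrument in a median regression. Their Theorem 1 gives asymptotic normality with variance $1/\{4f_\epsilon^2E(v^2)\}$, where $f_\epsilon$ is the error density at zero, provided that $s^3\log^3(p\vee n)=o(n)$.

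The cubic condition recurs in later work. The extension to heteroscedastic errors in \cite{BCK19} retains it, and uses sparse models both for a density-weighted version of (\ref{aux}) and for neighboring quantiles. Zhao, Kolar and Liu \cite{ZKL} dispense with sparsity of $\theta_0$ for homoscedastic errors, again under a cubic condition, which they suggest may be unavoidable for non-smooth losses. Other debiased quantile estimators rely on estimates of the conditional density or of an inverse Hessian \cite{BK,GW,YWZ,SX}; the last of these papers also contains minimax results for individualized treatment effects. When the errors are homoscedastic and both $\beta_0$ and $\theta_0$ are $s$-sparse, the general sample-splitting theory of \cite{DML} leads to the weaker condition $s\log p=o(n^{1/2})$. In mean regression that condition is known to suffice without sparsity of $\theta_0$ \cite{ZZ,JM14}, and to be sharp \cite{CG}.

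It is therefore natural to conjecture that $s\log p=o(n^{1/2})$ suffices in model (\ref{model}), with neither homoscedasticity nor an auxiliary equation. We disprove this conjecture and find the correct threshold. Let the conditional density of $\epsilon$ have H\"older smoothness $\kappa>0$ in its argument, with arbitrary dependence on $(d,x)$, and put
\begin{equation}\label{gamma}
r_n=\Big(\frac{s\log p}{n}\Big)^{1/2},\qquad \gamma=\min\Big(\kappa,\frac{2\kappa}{2\kappa+1}\Big).
\end{equation}
For homoscedastic errors with a Lipschitz density, put $\gamma=1$ instead. Our first main result is a root-$n$ consistent and uniformly asymptotically normal estimator under the condition
\begin{equation}\label{threshold}
s\log p=o\{n^{\gamma/(1+\gamma)}\}.
\end{equation}
Our second main result is that the minimax rate for $\alpha_0$ is $n^{-1/2}+r_n^{1+\gamma}$ when $p\geq s^{2+\nu}$ for some $\nu>0$, so that (\ref{threshold}) is sharp. The cases are as follows.
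\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
\hline
Errors & Minimax rate & Threshold for $s\log p$\\
\hline
Heteroscedastic, $\kappa\leq 1/2$ & $n^{-1/2}+r_n^{1+\kappa}$ & $n^{\kappa/(1+\kappa)}$\\
Heteroscedastic, $\kappa\geq 1/2$ & $n^{-1/2}+r_n^{(4\kappa+1)/(2\kappa+1)}$ & $n^{2\kappa/(4\kappa+1)}$\\
\quad in particular, $\kappa=1$ & $n^{-1/2}+r_n^{5/3}$ & $n^{2/5}$\\
Homoscedastic, $\kappa=1$ & $n^{-1/2}+r_n^{2}$ & $n^{1/2}$\\
\hline
\end{tabular}
\end{center}

As in \cite{BCK15}, we estimate $\alpha_0$ from the moment equation $E\{\varphi(y-d\alpha_0-x^\T\beta_0)w\}=0$, where $\varphi(t)=1/2-1\{t\leq0\}$ and the instrument $w$ is a function of $z=(d,x^\T)^\T$. Write $f_0=f_0(z)$ for the conditional density of $\epsilon$ at zero. The instrument must be nearly orthogonal to the controls and relevant for $d$:
\begin{equation}\label{wish}
\|E(f_0wx)\|_\infty\approx0,\qquad E(f_0wd)\geq c>0 .
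\end{equation}
The usual choice is the residual from a density-weighted projection of $d$ on $x$. Under our assumptions neither the density nor the projection can be estimated consistently. However, (\ref{wish}) asks for much less than consistency. We obtain it by running an online regression of $d$ on $x$ with kernel weights, and averaging a bounded transformation of its residual functions. A single inequality, (\ref{master}) below, then yields orthogonality, relevance and a bound on the variance.

The online regression is the exponentiated gradient method of \cite{KW}, and the averaging is an online-to-batch conversion \cite{CCG}. The first requirement in (\ref{wish}) is a weighted form of multiaccuracy \cite{HKRR}, for which exponential potentials were used in \cite{GJNPR}. It is also an out-of-sample counterpart of the constraint in \cite{JM14}. Recursively constructed debiasing weights appear in \cite{DMST}, for adaptively collected data.

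The lower bound rests on the fact that an average of distributions does not have the average of their medians. We hide a small sparse coefficient vector in the model, together with a narrow perturbation of the error density that points in the same direction. Neither can be detected, but their interaction moves the apparent value of $\alpha_0$ by $r_n^{1+\gamma}$. To our knowledge, the dependence of the threshold on the smoothness of the error density has not been established before.

We give two further results. In the homoscedastic model with (\ref{aux}), it is enough that either $\beta_0$ or $\theta_0$ meets the threshold $n^{1/2}$. Results of this type are known for linear regression \cite{JM18,BZ,BCNZ} and for average treatment effects \cite{BWZ}. We also derive a Bahadur representation that is uniform over many target coefficients.

Throughout, $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are the usual vector norms, $\|\cdot\|_0$ counts non-zero entries, and $\|g\|_{P,2}=\{E(g^2)\}^{1/2}$. The symbol $E_n$ denotes the sample average and $E_I$ the average over a subsample $I$. When $E$ or $\|\cdot\|_{P,2}$ is applied to an estimated function of $(y,z)$, the integration is over a fresh observation, with the estimates held fixed. We write $\phi$ and $\Phi$ for the standard normal density and distribution function, $\eta_0=(\alpha_0,\beta_0^\T)^\T$ and $\bar\kappa=\kappa\wedge1$. With $l$ the largest integer strictly less than $\kappa$, the H\"older norm of $g:\RR\to\RR$ is
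\[
|g|_\kappa=\max_{0\leq j\leq l}\sup_t|g^{(j)}(t)|+\sup_{t\neq t'}\frac{|g^{(l)}(t)-g^{(l)}(t')|}{|t-t'|^{\kappa-l}} .
\]
The law $P$ of the data, $p\geq3$ and $s\in\{1,\dots,p\}$ may all change with $n$. A limit holds uniformly over a class $\PP_n$ if it holds along every sequence $P_n\in\PP_n$.

\section{Methods, Conditions, and Results}

\subsection{The methods}
The procedures involve a number $L=L_n$, which is either a large constant or grows slowly. Set aside three disjoint blocks $I_1,I_2,I_3$, each of $m=\lfloor n/L\rfloor$ observations. The remaining $N=n-3m$ observations form the main sample, whose average we denote by $E_N$. The first block gives a pilot estimator and a search interval:
\begin{equation}\label{pilot}
\hat\eta=(\hat\alpha,\hat\beta^\T)^\T\in\arg\min_\eta\ E_{I_1}(|y-z^\T\eta|)+\lambda\|\eta\|_1,\qquad
\hat\A=[\hat\alpha\pm L^{-2/\bar\kappa}],
\end{equation}
where $\lambda=L^2(\log p/n)^{1/2}$.

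The second block is used for the following recursion. Its inputs are a number $h\in(0,1]$ and a jointly measurable family of real functions $g_\theta(y,z)$, $\theta\in\RR^p$. Put $\tau=(mh/\log p)^{1/2}$ and $B=\tau/L^3$, and let $\bar x$ have coordinates $x_j1\{|x_j|\leq\tau\}$. Number the observations in $I_2$ as $t=1,\dots,m$, start from $S_0=0\in\RR^p$, and set
\begin{equation}\label{recursion}
\theta_{tj}=\frac{B\sinh S_{t-1,j}}{\sum_{l=1}^p\cosh S_{t-1,l}}\quad(j=1,\dots,p),\qquad
S_t=S_{t-1}+\frac{h}{L\tau}\,g_{\theta_t}(y_t,z_t)\,\bar x_t .
\end{equation}

The main algorithm transforms residuals by $\psi(e)=e\min(1,L^2/e^2)$, with $\psi(0)=0$. This function satisfies
\begin{equation}\label{psi}
|\psi(e)|\leq L,\qquad \psi^2(e)\leq e\psi(e)=e^2\wedge L^2 .
\end{equation}
Let $\mathcal K$ be a bounded kernel supported on $[-1,1]$, with $\int\mathcal K=1$ and $\int t^j\mathcal K(t)dt=0$ for integers $1\leq j<\kappa$. Given a number $\bar r$, specified in each theorem, put
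\begin{equation}\label{kernel}
h=\bar r^{\,2/(2\kappa+1)},\qquad k(y,z)=h^{-1}\mathcal K\{(y-z^\T\hat\eta)/h\}.
\end{equation}
In the homoscedastic model we replace (\ref{kernel}) by $h=1$ and $k\equiv1$. Finally, $\omega(z)$ is a given weight function, which affects only the variance; the default is $\omega\equiv1$.

\begin{algo}\label{alg1} This algorithm requires no auxiliary equation.\\
\emph{Step} (i). Compute $\hat\eta$ and $\hat\A$ by (\ref{pilot}).\\
\emph{Step} (ii). Run (\ref{recursion}) with $g_\theta=k\,\omega\,\psi(d-x^\T\theta)$, and form the instrument
\[
\hat w(z)=\omega(z)\,\frac1m\sum_{t=1}^m\psi(d-x^\T\theta_t).
\]
\emph{Step} (iii). Report $\check\alpha\in\arg\min_{a\in\hat\A}|T(a)|$, where
\[
T(a)=2N^{1/2}E_N\{\varphi(y-da-x^\T\hat\beta)\hat w\}/\{E_N(\hat w^2)\}^{1/2}.
\]
\end{algo}

The variance of $\check\alpha$ and its estimator, which is of the type proposed in \cite{Powell}, are
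\[
\sigma_n^2=\frac{E(\hat w^2)}{4J^2},\qquad \hat\sigma_n^2=\frac{E_N(\hat w^2)}{4\hat J^2},
\]
where $J=E(f_0\hat wd)$ and $\hat J=(n^{1/3}/2)E_N(1\{|y-z^\T\hat\eta|\leq n^{-1/3}\}\hat wd)$.

The second algorithm is for the homoscedastic model when $\theta_0$ is sparser than $\beta_0$. It applies the recursion to the signs of the residuals rather than to the instrument.

\begin{algo}\label{alg2} This algorithm uses the auxiliary equation (\ref{aux}).\\
\emph{Step} (i). From $I_1$ compute $\hat\eta$ and $\hat\A$ by (\ref{pilot}), and an estimator $\hat\theta$ of $\theta_0$. Put $\hat v=d-x^\T\hat\theta$. Let $\tilde\alpha$ minimize $|E_{I_3}\{\varphi(y-da-x^\T\hat\beta)\hat v\}|$ over $a\in\hat\A$.\\
\emph{Step} (ii). Run (\ref{recursion}) with $h=1$ and $g_\theta=\varphi(y-d\tilde\alpha-x^\T\hat\beta-x^\T\theta)$, and put
\[
\bar\varphi_a=\frac1m\sum_{t=1}^m\varphi\{y-d\tilde\alpha-x^\T\hat\beta-x^\T\theta_t-(a-\tilde\alpha)\hat v\}.
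\]
\emph{Step} (iii). Report $\check\alpha\in\arg\min_{a\in\hat\A}|T(a)|$, where $T(a)=2N^{1/2}E_N(\bar\varphi_a\hat v)/\{E_N(\hat v^2)\}^{1/2}$.
\end{algo}

Apart from the pilot estimators, each algorithm consists of one pass of (\ref{recursion}) and the minimization of step functions of one variable.

\subsection{Regularity conditions}
Fix constants $\kappa>0$ and $0<c_1\leq1\leq C_1$, and a positive sequence $\delta_n\to0$. We always assume that $c_1\leq\omega\leq C_1$.

\begin{condition}\label{c1}
(i) Model (\ref{model}) holds with $\|\beta_0\|_0\leq s$.
(ii) $E\{\max_{j\leq p+1}E_n(z_{j}^2)\}\leq C_1$.
(iii) Every $\zeta$ in the cone $\mathcal C=\{\zeta\in\RR^{p+1}:\|\zeta\|_1\leq6s^{1/2}\|\zeta\|\}$ satisfies
\[
c_1\|\zeta\|^2\leq E\{(z^\T\zeta)^2\}\leq C_1\|\zeta\|^2,\qquad r_nE(|z^\T\zeta|^3)\leq C_1\delta_n\|\zeta\|^3 .
\]
(iv) $\inf_{\theta\in\RR^p}E\{(d-x^\T\theta)^2\wedge C_1\}\geq c_1$.
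\end{condition}

\begin{condition}\label{c2}
Given $z$, the error has a density $f(\cdot\mid z)$ such that $|f(\cdot\mid z)|_\kappa\leq C_1$ and $f_0(z)=f(0\mid z)\geq c_1$ almost surely.
\end{condition}

Parts (ii) and (iii) of Condition \ref{c1} give the pilot estimator its usual rate. For designs with $E(|z^\T\zeta|^3)\leq C_1\|\zeta\|^3$, such as sub-Gaussian ones, the last inequality in (iii) only asks that $s\log p=o(n)$. Part (iv) says that $d$ is not almost a linear function of the controls. Neither linearity of $E(d\mid x)$ nor sparsity of any projection of $d$ is assumed. Condition \ref{c2} places no restriction on how the density varies with $z$ and requires no moments of $\epsilon$.

Let $\PP_n(\kappa)$ be the class of laws satisfying Conditions \ref{c1} and \ref{c2}. Let $\Phom$ be the subclass of $\PP_n(1)$ in which $\epsilon$ is independent of $z$. Below, $\PP_n$ stands for either class. For $\PP_n(\kappa)$ we take $\gamma$ from (\ref{gamma}) and use (\ref{kernel}). For $\Phom$ we take $\kappa=\gamma=1$, $h=1$ and $k\equiv1$.

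We say that $L$ \emph{grows slowly} if $L_n\to\infty$ and $L_n^A\delta_n\to0$ for every $A>0$. An example is $L_n=\log(1/\delta_n)$.

\subsection{Results}
The first theorem is deduced in Appendix \ref{appB} from the more general Theorem \ref{th3}.

\begin{theorem}\label{th1}
Suppose that $s\log p\leq\delta_nn^{\gamma/(1+\gamma)}$ and that $L$ grows slowly. Apply Algorithm \ref{alg1} with $\bar r=n^{-1/(2+2\gamma)}$. Then, uniformly over $\PP_n$,
\[
\sigma_n^{-1}n^{1/2}(\check\alpha-\alpha_0)\to N(0,1),\qquad T^2(\alpha_0)\to\chi_1^2
\]
in distribution, and $\hat\sigma_n/\sigma_n\to1$ in probability. With probability tending to one, $\sigma_n$ lies between two positive constants. If in addition $\|f_0-c_P\omega\|_{P,2}\leq L^{-3}$ for some number $c_P$, then with probability tending to one
\begin{equation}\label{variance}
\sigma_n^2\leq\frac{1+o(1)}{4\inf_\theta E[f_0^2\{(d-x^\T\theta)^2\wedge L^2\}]} .
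\end{equation}
\end{theorem}

Consequently, with $q=\Phi^{-1}(1-\xi/2)$, both $[\check\alpha\pm q\hat\sigma_nn^{-1/2}]$ and $\{a\in\hat\A:|T(a)|\leq q\}$ have coverage tending to $1-\xi$ uniformly over $\PP_n$. The bandwidth does not depend on $s$; for $\kappa=1$ it is $n^{-1/5}$. Apart from the truncation at $L^2$, the right side of (\ref{variance}) is the efficiency bound under a conditional median restriction \cite{NP}. The additional hypothesis is automatic for homoscedastic errors and $\omega\equiv1$. In general it asks for a rough approximation to the shape of $f_0$, and a wrong choice of $\omega$ does not affect coverage.

The next corollary specializes the theorem to the setting of \cite{BCK15}. Each of its hypotheses is implied by Condition 1 of that paper.

\begin{corollary}\label{cor1}
Let (\ref{model}) and (\ref{aux}) hold with $\|\beta_0\|_0\leq s$, and let $\epsilon$ be independent of $z$ with density $f$. Suppose that, for positive constants $c,C$ and some $\ell_n\to\infty$:
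(a) $f_\epsilon=f(0)\geq c$ and $f\vee|f'|\leq C$;
(b) $E(v^2\mid x)\geq c$, $E(|v|^3\mid x)\leq C$ and $E(d^4)\leq C$;
(c) $c\|\zeta\|^2\leq E\{(z^\T\zeta)^2\}\leq C\|\zeta\|^2$ whenever $\|\zeta\|_0\leq\ell_ns$;
(d) $\|x\|_\infty\leq K_n$ almost surely, where
\[
(K_n^2+\log p)\,s^2\log p=o(n).
\]
Then Theorem \ref{th1} applies with $\PP_n=\Phom$, $\omega\equiv1$ and suitable $c_1,C_1,\delta_n$. Moreover, with probability tending to one, $\sigma_n^2\leq\{1+o(1)\}/\{4f_\epsilon^2E(v^2)\}$, with equality if $\|\theta_0\|_0\leq s$.
\end{corollary}

Theorem 1 of \cite{BCK15} requires in addition that $\|\theta_0\|_0\leq s$, that the pilot estimator be sparse, and that $\{K_n^4+(K_n^2\vee M_n^4)s^2+M_n^2s^3\}\log^3(p\vee n)=o(n)$, where $M_n\geq1\vee|x^\T\theta_0|$.

Theorem \ref{th1} puts the whole sparsity requirement on $\beta_0$. Under homoscedasticity it can be moved to $\theta_0$.

\begin{condition}\label{c3}
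Equation (\ref{aux}) holds with $E(|v|^3)\leq C_1$. For some $s_d\geq1$, with probability tending to one,
\[
\|x^\T(\hat\theta-\theta_0)\|_{P,2}+s_d^{-1/2}\|\hat\theta-\theta_0\|_1\leq L^{C_1}(s_d\log p/n)^{1/2}.
\]
\end{condition}

This is the standard rate of the lasso when $\|\theta_0\|_0\leq s_d$. It holds, for example, if $x$ and $v$ are sub-Gaussian and the eigenvalues of $E(xx^\T)$ lie between two positive constants \cite{BRT,RZ}.

\begin{theorem}\label{th2}
Suppose that $s_d\log p\leq\delta_nn^{1/2}$ and that $L$ grows slowly. Along every sequence of laws in $\Phom$ satisfying Condition \ref{c3}, the output of Algorithm \ref{alg2} satisfies
\[
\{4f_\epsilon^2E(v^2)\}^{1/2}n^{1/2}(\check\alpha-\alpha_0)\to N(0,1),\qquad T^2(\alpha_0)\to\chi^2_1
\]
in distribution.
\end{theorem}

For the sub-Gaussian designs just described, Theorems \ref{th1} and \ref{th2} together give root-$n$ inference in the model of \cite{BCK15} whenever $s\log p=o(n)$ and $(s\wedge s_d)\log p=o(n^{1/2})$. The algorithm is chosen according to which of $s$ and $s_d$ is smaller.

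\subsection{Extension to many target coefficients}
Now let the targets $\alpha_1,\dots,\alpha_{p_1}$ be the first $p_1\leq p+1$ entries of $\eta_0$, and put $b_n=\{\log(ep_1)\}^{1/2}$. We apply Algorithm \ref{alg1} once for each $j\leq p_1$, with $z_j$ in the role of $d$ and the other coordinates of $z$ in the role of $x$. The blocks and the pilot $\hat\eta$ are shared. A subscript $j$ marks the quantities belonging to the $j$th target.

\begin{theorem}\label{th3}
Suppose that $L$ grows slowly and that
\begin{equation}\label{growth}
s\log p\leq\delta_n(n^\gamma/b_n^2)^{1/(1+\gamma)},\qquad r_n\log^2p_1\leq\delta_n .
\end{equation}
Take $\bar r=(nb_n^2)^{-1/(2+2\gamma)}$. Then, uniformly over the laws that belong to $\PP_n$ for each of the $p_1$ choices of $d$, with probability tending to one,
\[
\max_{j\leq p_1}\Big|N^{1/2}\sigma_{nj}^{-1}(\check\alpha_j-\alpha_j)-\frac{2N^{1/2}E_N\{\varphi(\epsilon)\hat w_j\}}{\|\hat w_j\|_{P,2}}\Big|=o(b_n^{-1}).
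\]
\end{theorem}

For homoscedastic errors, (\ref{growth}) holds with a suitable $\delta_n$, for every $p_1$, if $s^2\log^3p+s\log^5p=o(n)$. For non-smooth scores, Theorem 2 of \cite{BCK15} asks for $s^3\log^5(p\vee n)=o(n)$ and for sparse estimators of all $p_1$ auxiliary regressions.

The leading term is pivotal given the regressors, so critical values can be simulated as in \cite{BCK19}. Let $e_i$ be independent random signs. Let $\hat c$ be the $(1-\xi)$-quantile, given the data, of $\max_jN^{1/2}|E_N(e\hat w_j)|/\{E_N(\hat w_j^2)\}^{1/2}$.

\begin{corollary}\label{cor2}
Under the hypotheses of Theorem \ref{th3}, the sets $\hat C_j=\{a\in\hat\A_j:|T_j(a)|\leq\hat c+(Lb_n)^{-1}\}$ satisfy
\[
\Pr(\alpha_j\in\hat C_j\text{ for all }j\leq p_1)\geq1-\xi-o(1).
\]
With probability tending to one, $\hat C_j\subset[\check\alpha_j\pm\sigma_{nj}N^{-1/2}\{\hat c+o(b_n^{-1})\}]$ for all $j\leq p_1$. Both statements hold uniformly.
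\end{corollary}

\section{Minimax rates and sharpness of the thresholds}

In this section $c_1$ is assumed small enough and $C_1$ large enough, depending only on $\kappa$, so that the classes contain the laws constructed in Appendix \ref{appD}.

\begin{theorem}\label{th4}
Suppose that $r_n\leq\delta_n$, $p\to\infty$ and $p\geq s^{2+\nu}$ for a fixed $\nu>0$. Put $R_n=n^{-1/2}+r_n^{1+\gamma}$. For every $\xi\in(0,1/2)$ there are constants $c,C>0$ such that
\begin{align}
\liminf_{n\to\infty}\ \inf_{\bar\alpha}\sup_{P\in\PP_n}\Pr_P(|\bar\alpha-\alpha_0|\geq cR_n)&\geq1/2-\xi,\label{lower}\\
\limsup_{n\to\infty}\ \sup_{P\in\PP_n}\Pr_P(|\check\alpha-\alpha_0|>CR_n)&\leq\xi.\label{upper}
\end{align}
Here the infimum is over all estimators, and $\check\alpha$ is given by Algorithm \ref{alg1} with $\bar r=r_n$ and a sufficiently large constant $L$.
\end{theorem}

\begin{corollary}\label{cor3}
Suppose that $r_n\leq\delta_n$ and $p\geq n^{2\gamma/(1+\gamma)+\nu}$ for a fixed $\nu>0$, and let $\xi\in(0,1/2)$. Confidence intervals for $\alpha_0$ with length $O(n^{-1/2})$ and asymptotic coverage at least $1-\xi$ uniformly over $\PP_n$ exist if and only if
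\[
s\log p=O\{n^{\gamma/(1+\gamma)}\}.
\]
\end{corollary}

In every heteroscedastic class $2\gamma/(1+\gamma)<1$, so the corollary covers the entire high-dimensional range $p\geq n$.

\begin{remark}
In the least favorable laws for $\PP_n(\kappa)$, the variables $d,x_1,\dots,x_p$ are independent random signs. The conditional error densities converge uniformly to $\phi$, and the density-weighted projections of $d$ on $x$ are $s$-sparse. Hence the heteroscedastic rates cannot be improved by knowing the design, by randomizing $d$, or by assuming that these projections are sparse. For $\Phom$, the bound (\ref{lower}) is essentially that of \cite{RSZZ,CG}; we include the short proof for completeness.
\end{remark}

\begin{remark}
The change of regime at $\kappa=1/2$ can be read off the proof. The bias of $\check\alpha$ has three parts, of orders $r_n^2h^{-1/2}$, $r_nh^\kappa$ and $r_n^{1+\bar\kappa}$. They come from the noise in the kernel weights, the bias of the kernel, and the curvature of the conditional distribution function. At the best bandwidth the third part dominates exactly when $\kappa<1/2$.
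\end{remark}

\begin{remark}
We do not determine the minimax rate when $p$ is of order $s^2$ or smaller; the lower bound of \cite{CG} has the same restriction. We treat exactly sparse median regression, and not the approximately sparse Z-problems of \cite{BCK15}. The powers of $L$ in the algorithms were chosen to keep the proofs short, and we make no claim about finite-sample performance.
\end{remark}

\appendix

\section{Auxiliary results}

In Appendices A--C, the letters $c,C,A$ denote positive constants that depend only on $c_1,C_1,\kappa$ and $\mathcal K$, and may change between appearances. We assume that $L$ exceeds a large constant of this kind and that $L^A\delta_n\to0$ for every $A$. Both constant and slowly growing $L$ are thus allowed. All statements are for large $n$, uniformly in $P$. We write $a\lel b$ for $a\leq L^Ab$, and $o_L(1)$ for a quantity bounded in absolute value by $L^A\delta_n^c$. Condition \ref{c1} (iii), applied to a coordinate vector, gives $n^{-1/2}\leq r_n\leq C\delta_n$. Hence every positive power of $r_n$ is $o_L(1)$. The conditional distribution function of $\epsilon$ is denoted by $F(\cdot\mid z)$.

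\subsection{Maximal inequalities}
For a sample of size $N$, let $\GG(g)=N^{1/2}\{E_N(g)-E(g)\}$. Part (a) of the next lemma follows from Theorem 2.14.1 of \cite{vdVW}, and part (b) from Corollary 5.1 of \cite{CCK}.

\begin{lemma}\label{lem:max}
Let $\F$ be a pointwise measurable class with envelope $H$. Suppose that, for every finitely discrete probability measure $Q$ and every $\varepsilon\in(0,1]$, the class is covered by $(D/\varepsilon)^V$ balls of radius $\varepsilon\|H\|_{Q,2}$ in $L^2(Q)$, where $D\geq e$ and $V\geq1$. Then the following hold with a universal constant $C$.

(a) $E\{\sup_{g\in\F}|\GG(g)|\}\leq C(V\log D)^{1/2}\|H\|_{P,2}$.

(b) If $H$ is constant and $\sup_{g\in\F}E(g^2)\leq\varsigma^2\leq H^2$, then
\[
E\Big\{\sup_{g\in\F}|\GG(g)|\Big\}\leq C\big[\{V\varsigma^2\log(DH/\varsigma)\}^{1/2}+N^{-1/2}VH\log(DH/\varsigma)\big].
\]
\end{lemma}

We apply the lemma to finite classes and to classes of the form $\varphi(e_1-ae_2)e_3$ or $\{\varphi(e_1-ae_2)-\varphi(\epsilon)\}e_3$, where $e_1,e_2,e_3$ are fixed functions and $a$ ranges over an interval. On each of the sets $\{e_2\geq0\}$ and $\{e_2<0\}$, the events $\{e_1\leq ae_2\}$ are nested in $a$. Splitting the functions accordingly gives two pointwise measurable classes that satisfy the covering condition, for any $H\geq|e_3|$, with universal $D$ and $V$. For a union over $p_1$ targets, $D$ is multiplied by $p_1$.

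\subsection{The pilot estimator}
For an integrable function $u$ of $z$, let $\mathcal Q(u)=E(|\epsilon-u|-|\epsilon|)$. By Condition \ref{c2}, $f(t\mid z)\geq c_1/2$ for $|t|\leq c$. Therefore
\begin{equation}\label{Q}
cE(u^2\wedge1)\leq\mathcal Q(u)=2E\Big[\int_0^u\{F(t\mid z)-1/2\}dt\Big]\leq E(|u|).
\end{equation}
The following rate is due to \cite{BC}. We prove it under our conditions by the convexity argument of \cite{vdG}.

\begin{lemma}\label{lem:pilot}
With probability at least $1-C/L$,
\[
\|\zeta\|+s^{-1/2}\|\zeta\|_1+\|z^\T\zeta\|_{P,2}\leq CL^2r_n
\]
for $\zeta=\hat\eta-\eta_0$ and for every vector obtained from it by setting some entries to zero.
\end{lemma}

\begin{proof}
Put $\rho_n=c_1r_n/(2C_1\delta_n)$. Since $u^2\wedge1\geq u^2-|u|^3$, Condition \ref{c1} (iii) and (\ref{Q}) give $\mathcal Q(z^\T\zeta)\geq c\|\zeta\|^2$ for $\zeta\in\mathcal C$ with $\|\zeta\|\leq\rho_n$. By convexity along rays, $\mathcal Q(z^\T\zeta)\geq c\|\zeta\|(\|\zeta\|\wedge\rho_n)$ on all of $\mathcal C$. As $\lambda s^{1/2}=L^2r_n=o(\rho_n)$, there is a constant $C_2$ such that
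\begin{equation}\label{implication}
\zeta\in\mathcal C,\quad \mathcal Q(z^\T\zeta)\leq6\lambda s^{1/2}\|\zeta\|\quad\Longrightarrow\quad\|\zeta\|\leq C_2\lambda s^{1/2}.
\end{equation}
Let $R=7C_2\lambda s$ and $Z=\sup_{\|\zeta\|_1\leq R}|E_{I_1}(|\epsilon-z^\T\zeta|-|\epsilon|)-\mathcal Q(z^\T\zeta)|$. Symmetrization, contraction and Hoeffding's inequality give
\[
E(Z)\leq CR(\log p/m)^{1/2}\big[E\{\max_jE_{I_1}(z_j^2)\}\big]^{1/2}\leq C\lambda R/L,
\]
where we used $E_{I_1}(z_j^2)\leq(n/m)E_n(z_j^2)$. Hence $Z\leq\lambda R/2$ with probability at least $1-C/L$, and we work on this event.

Suppose that $\|\zeta\|_1\leq R$ and that the objective in (\ref{pilot}) is no larger at $\eta_0+\zeta$ than at $\eta_0$. Since $\|\eta_0\|_0\leq2s$, we have $\|\eta_0+\zeta\|_1-\|\eta_0\|_1\geq\|\zeta\|_1-3s^{1/2}\|\zeta\|$, and so
\begin{equation}\label{basic}
\mathcal Q(z^\T\zeta)+\lambda\|\zeta\|_1\leq\lambda R/2+3\lambda s^{1/2}\|\zeta\| .
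\end{equation}
If $\|\hat\eta-\eta_0\|_1\geq R$, then by convexity some such $\zeta$ has $\|\zeta\|_1=R$. For this vector (\ref{basic}) gives $R\leq6s^{1/2}\|\zeta\|$ and $\mathcal Q(z^\T\zeta)\leq3\lambda s^{1/2}\|\zeta\|$. By (\ref{implication}), $R\leq6C_2\lambda s$, a contradiction.

Thus $\zeta=\hat\eta-\eta_0$ satisfies $\|\zeta\|_1<R$ and (\ref{basic}). Either $\|\zeta\|\leq R/(6s^{1/2})$, or the hypotheses of (\ref{implication}) hold. In both cases $\|\zeta\|\leq C\lambda s^{1/2}$. Finally, split any vector $\zeta$ into blocks of $s$ entries in decreasing order of magnitude. Each block lies in $\mathcal C$, and their norms sum to at most $\|\zeta\|+s^{-1/2}\|\zeta\|_1$. Hence $\|z^\T\zeta\|_{P,2}\leq C_1^{1/2}(\|\zeta\|+s^{-1/2}\|\zeta\|_1)$, which completes the proof.
\end{proof}

\subsection{The recursion}
The next lemma uses only second moments of the controls. It needs no convexity or continuity of $g_\theta$ in $\theta$.

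\begin{lemma}\label{lem:rec}
Suppose that the family $g_\theta$ does not depend on the observations in $I_2$, and that $|g_\theta|\leq CL/h$ and $E(|g_\theta|\mid z)\leq CL$ for all $\theta$. Then, with probability at least $1-3/(pL)$, the iterates (\ref{recursion}) satisfy
\[
B\Big\|\frac1m\sum_{t=1}^mE(g_{\theta_t}x)\Big\|_\infty\leq\frac1m\sum_{t=1}^mE(g_{\theta_t}x^\T\theta_t)+\frac CL .
\]
\end{lemma}

\begin{proof}
Let $E_{t-1}$ denote expectation given the family $g_\theta$ and the first $t-1$ observations of $I_2$. Put
\[
\mu=\frac h{L\tau},\qquad \Delta_t=S_t-S_{t-1},\qquad \bar\Delta_t=E_{t-1}(\Delta_t)=\mu E(g_{\theta_t}\bar x),\qquad \pi_{tj}=\frac{\cosh S_{t-1,j}}{\sum_l\cosh S_{t-1,l}} .
\]
Then $\|\theta_t\|_1\leq B$ and $|\Delta_{tj}|\leq C$. Since $E(x_j^2)\leq C_1$, we also have $E_{t-1}(\Delta_{tj}^2)\leq C\mu^2L^2/h=C\log p/m$.

Let $(X_t)$ be any of the $2p+2$ sequences
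\[
\pm(\Delta_{tj}-\bar\Delta_{tj})\quad(j\leq p),\qquad (\Delta_t-\bar\Delta_t)^\T\theta_t/B,\qquad \sum_j\pi_{tj}\Delta_{tj}^2 .
\]
In each case $|X_t|\leq C$, and both $E_{t-1}(X_t)$ and $E_{t-1}(X_t^2)$ are at most $C\log p/m$. From $e^{X_t}\leq1+X_t+CX_t^2$ we get $E\{\exp(\sum_tX_t)\}\leq p^C$. By Markov's inequality, $\sum_tX_t\leq(C+2)\log p+\log L$ except with probability $1/(p^2L)$. So with probability at least $1-3/(pL)$ all $2p+2$ sums are at most $CL\log p$.

Consider the potential $\Psi(S)=\log(p^{-1}\sum_j\cosh S_j)$, which satisfies $\Psi(0)=0$ and $\Psi(S)\geq\|S\|_\infty-\log(2p)$. For bounded $u$ we have $\cosh(a+u)\leq\cosh a+u\sinh a+Cu^2\cosh a$, whence
\[
\Psi(S_t)-\Psi(S_{t-1})\leq\Delta_t^\T\theta_t/B+C\sum_j\pi_{tj}\Delta_{tj}^2 .
\]
Summing over $t$ and using the preceding bounds gives
\[
\Big\|\sum_t\bar\Delta_t\Big\|_\infty\leq\sum_t\bar\Delta_t^\T\theta_t/B+CL\log p .
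\]
Multiply by $B/(m\mu)$ and note that $B\log p/(m\mu)=L^{-2}$. This is the assertion with $\bar x$ in place of $x$. Since $|E\{g_\theta(x_j-\bar x_j)\}|\leq CLE(x_j^2)/\tau$, restoring $x$ changes each side by at most $CLB/\tau=CL^{-2}$.
\end{proof}

\section{Proofs of Theorems \ref{th1} and \ref{th3} and their corollaries}\label{appB}

\subsection{Proof of Theorem \ref{th3}}
Steps 1 and 2 use only that $r_n\leq\bar r\leq r_n^{1/2}$, and they remain valid for constant $L$. In the present setting these inequalities follow from (\ref{growth}), whose first part says that $r_n^2\leq\delta_n\bar r^2$, and from $\bar r\leq n^{-1/4}\leq r_n^{1/2}$. We also note that $b_nn^{-1/2}\leq2r_n$. We omit the index $j$; every bound holds for all targets at once.

\textit{Step} 1. We establish the properties of the instrument. By (\ref{psi}) and Condition \ref{c2}, Lemma \ref{lem:rec} applies to $g_\theta=k\omega\psi(d-x^\T\theta)$. With probability at least $1-C/L$, the conclusions of Lemmas \ref{lem:pilot} and \ref{lem:rec} hold for all $p_1\leq p+1$ targets. From now on we condition on $I_1\cup I_2$ and assume this event.

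In the homoscedastic case let $\bar f=f_0$, which is a constant. Otherwise let
\[
\bar f(z)=E(k\mid z)=\int\mathcal K(t)f\{z^\T(\hat\eta-\eta_0)+ht\mid z\}\,dt .
\]
By Taylor's theorem, $|\bar f-f_0|\leq C\{h^\kappa+|z^\T(\hat\eta-\eta_0)|^{\bar\kappa}\}$. Here $h^\kappa\leq\bar r^\gamma$ and $r_n^{\bar\kappa}\leq\bar r^\gamma$. Thus in both cases
\begin{equation}\label{fbar}
|\bar f|\leq C,\qquad\|\bar f-f_0\|_{P,2}\lel\bar r^\gamma=o_L(1),\qquad r_nh^{-1/2}\leq\bar r^\gamma .
\end{equation}
Put $\hat q=m^{-1}\sum_t\{(d-x^\T\theta_t)^2\wedge L^2\}$. By (\ref{psi}),
\[
\psi(d-x^\T\theta)\,x^\T\theta=\psi(d-x^\T\theta)\,d-(d-x^\T\theta)^2\wedge L^2 .
\]
Hence the inequality of Lemma \ref{lem:rec}, multiplied by $f_0$ in the homoscedastic case, reads
\begin{equation}\label{master}
B\|E(\bar f\hat wx)\|_\infty+E(\bar f\omega\hat q)\leq E(\bar f\hat wd)+C/L .
\end{equation}

We draw two conclusions from (\ref{master}). First, $|\hat w|\leq C_1L$ and $\hat q\leq L^2$, so
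\begin{equation}\label{balance}
\|E(\bar f\hat wx)\|_\infty\leq CL^2/B\lel\{\log p/(nh)\}^{1/2}.
\end{equation}
Combining this with Lemma \ref{lem:pilot} and (\ref{fbar}), we obtain
\begin{equation}\label{orth}
\begin{split}
|E\{f_0\hat wx^\T(\hat\beta-\beta_0)\}|
&\leq\|E(\bar f\hat wx)\|_\infty\|\hat\beta-\beta_0\|_1+C_1L\|\bar f-f_0\|_{P,2}\|x^\T(\hat\beta-\beta_0)\|_{P,2}\\
&\lel r_n^2h^{-1/2}+r_n\bar r^\gamma\lel r_n\bar r^\gamma .
\end{split}
\end{equation}
Second, drop the first term in (\ref{master}) and replace $\bar f$ by $f_0$, at a cost of $o_L(1)$. This gives the first inequality below, and the second follows from (\ref{psi}) and Jensen's inequality:
\begin{equation}\label{relevance}
J\geq E(f_0\omega\hat q)-C/L,\qquad E(\hat w^2)\leq E(\omega^2\hat q).
\end{equation}
Condition \ref{c1} (iv) gives $E(\hat q)\geq c_1$. Since $L$ is large, (\ref{relevance}) implies $J\geq c$ and $E(\hat w^2)\leq CJ$. Also $J\leq C\|\hat w\|_{P,2}$ by the Cauchy--Schwarz inequality. Therefore
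\begin{equation}\label{bounded}
c\leq J\leq C,\qquad c\leq\|\hat w\|_{P,2}\leq C,\qquad c\leq\sigma_n\leq C .
\end{equation}

\textit{Step} 2. We derive the rate of $\check\alpha$. Let $u_a=d(a-\alpha_0)+x^\T(\hat\beta-\beta_0)$ and
\[
M_N(a)=E_N\{\varphi(\epsilon-u_a)\hat w\},\qquad M(a)=-E[\{F(u_a\mid z)-1/2\}\hat w],\qquad U_N=E_N\{\varphi(\epsilon)\hat w\}.
\]
Then $M$ is the mean of $M_N$, and $\check\alpha$ minimizes $|M_N|$ over $\hat\A$. By Lemma \ref{lem:pilot},
\[
[\alpha_0\pm L^{-2/\bar\kappa}/2]\subset\hat\A\subset[\alpha_0\pm2L^{-2/\bar\kappa}].
\]
We have $|F(u\mid z)-1/2-f_0u|\leq C_1|u|^{1+\bar\kappa}$ and $E(|u_a|^{1+\bar\kappa})\leq\|u_a\|_{P,2}^{1+\bar\kappa}$. Together with (\ref{orth}), these yield
\begin{equation}\label{linear}
|M(a)+J(a-\alpha_0)|\leq CL|a-\alpha_0|^{1+\bar\kappa}+L^Ar_n\bar r^\gamma .
\end{equation}
On $\hat\A$ the first term on the right is at most $C|a-\alpha_0|/L\leq J|a-\alpha_0|/2$. By Lemma \ref{lem:max} (a) and Markov's inequality, with probability at least $1-C/L$,
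\begin{equation}\label{crude}
\sup_{a\in\hat\A}|M_N(a)-M(a)|+|U_N|+|E_N(\hat w^2)-E(\hat w^2)|\lel b_nn^{-1/2}.
\end{equation}
It follows that $|M_N(\alpha_0)|\lel b_nn^{-1/2}+r_n\bar r^\gamma$ and that
\begin{equation}\label{localize}
|a-\alpha_0|\lel|M_N(a)|+b_nn^{-1/2}+r_n\bar r^\gamma\qquad(a\in\hat\A).
\end{equation}
Since $|M_N(\check\alpha)|\leq|M_N(\alpha_0)|$, we conclude that, with probability at least $1-C/L$,
\begin{equation}\label{rate}
|\check\alpha-\alpha_0|\lel b_nn^{-1/2}+r_n\bar r^\gamma .
\end{equation}

\textit{Step} 3. We linearize $M_N$. Fix a constant $A_0$, on which the constants in this step may depend. For $|a-\alpha_0|\leq L^{A_0}r_n$, the functions $\{\varphi(\epsilon-u_a)-\varphi(\epsilon)\}\hat w$ are bounded by $C_1L$ and have second moments at most $CL^2E(|u_a|)\lel r_n$. Put $\varrho=r_n\log(ep_1/r_n)$. By Lemma \ref{lem:max} (b), Markov's inequality and $n^{-1/2}\leq r_n$, with probability at least $1-C/L$,
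\[
\sup_{|a-\alpha_0|\leq L^{A_0}r_n}\big|\GG[\{\varphi(\epsilon-u_a)-\varphi(\epsilon)\}\hat w]\big|\lel\varrho^{1/2}+\varrho .
\]
By (\ref{growth}), $r_nb_n^4\leq C\delta_n$. Since $\log(1/r_n)\leq2r_n^{-1/2}$, we get $b_n^2\varrho\leq r_nb_n^4+2(r_nb_n^4)^{1/2}=o_L(1)$. Moreover,
\[
n^{1/2}b_nr_n^{1+\bar\kappa}\leq n^{1/2}b_nr_n\bar r^\gamma\leq\delta_n^{1/2}n^{1/2}b_n\bar r^{1+\gamma}=\delta_n^{1/2}.
\]
Now $M_N(a)=U_N+M(a)+N^{-1/2}\GG[\{\varphi(\epsilon-u_a)-\varphi(\epsilon)\}\hat w]$. So (\ref{linear}) gives
\begin{equation}\label{expansion}
\sup_{|a-\alpha_0|\leq L^{A_0}r_n}|M_N(a)-U_N+J(a-\alpha_0)|=o_L(1)\,n^{-1/2}b_n^{-1}.
\end{equation}

\textit{Step} 4. Let $a^*=\alpha_0+U_N/J$. By (\ref{crude}) and (\ref{rate}), both $a^*$ and $\check\alpha$ lie within $L^{A_0}r_n$ of $\alpha_0$ if $A_0$ is large. In particular $a^*\in\hat\A$. Applying (\ref{expansion}) at $a^*$ shows that $|M_N(\check\alpha)|\leq|M_N(a^*)|=o_L(1)n^{-1/2}b_n^{-1}$. Applying it at $\check\alpha$ then gives
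\[
\check\alpha-\alpha_0=U_N/J+o_L(1)\,n^{-1/2}b_n^{-1}.
\]
The theorem follows from (\ref{bounded}) and $\sigma_n=\|\hat w\|_{P,2}/(2J)$, because the excluded events have probability at most $C/L\to0$. \qed

\subsection{Proof of Theorem \ref{th1}}
Take $p_1=1$ above, so that $b_n=1$ and (\ref{growth}) holds. Given $I_1\cup I_2$, the variables $2\varphi(\epsilon_i)\hat w(z_i)/\|\hat w\|_{P,2}$ in the main sample are independent and identically distributed, with mean zero and unit variance. They are bounded by $CL=o(N^{1/2})$. By the Berry--Esseen theorem, $2N^{1/2}U_N/\|\hat w\|_{P,2}\to N(0,1)$. Since $N/n\to1$, Theorem \ref{th3} gives the limit law of $\check\alpha$. That of $T(\alpha_0)$ follows from (\ref{expansion}) at $a=\alpha_0$ and (\ref{crude}). The bounds on $\sigma_n$ are in (\ref{bounded}).

Given $I_1\cup I_2$, the bias of $\hat J$ is $\lel n^{-\bar\kappa/3}+r_n^{\bar\kappa}$ and its variance is at most $CL^2n^{-2/3}$. Both are $o_L(1)$, so $\hat\sigma_n/\sigma_n\to1$ in probability.

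Suppose finally that $\|f_0-c_P\omega\|_{P,2}\leq L^{-3}$. Then $c\leq c_P\leq C$. Put $W=E(f_0^2\hat q)\geq c$. Since $\hat q\leq L^2$, (\ref{relevance}) gives $c_PJ\geq W-C/L$ and $c_P^2E(\hat w^2)\leq W+C/L$. Hence $\sigma_n^2\leq(1+C/L)/(4W)$. As $W$ is at least the infimum in (\ref{variance}), the proof is complete. \qed

\subsection{Proof of Corollary \ref{cor1}}
Here constants depend on those in (a)--(c). Condition \ref{c2} holds with $\kappa=1$ by (a). The exponential moment bound for sums of variables in $[0,K_n^2]$ gives $E\{\max_jE_n(x_j^2)\}\leq C(1+K_n^2\log p/n)$, which proves Condition \ref{c1} (ii).

For Condition \ref{c1} (iii), split $\zeta\in\mathcal C$ into blocks of $\lfloor\ell_ns\rfloor$ entries in decreasing order of magnitude. The norms of all blocks after the first sum to at most $\|\zeta\|_1/\lfloor\ell_ns\rfloor^{1/2}=o(\|\zeta\|)$. So (c) gives the bounds on second moments. Writing $\zeta_x$ for the last $p$ entries of $\zeta$, we also have
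\[
E(|z^\T\zeta|^3)\leq4\|\zeta\|^3E(|d|^3)+4K_n\|\zeta\|_1E\{(x^\T\zeta_x)^2\}\leq C(1+K_ns^{1/2})\|\zeta\|^3 .
\]
By (d) we may therefore take $\delta_n=r_n(1+K_ns^{1/2})+n^{-1/2}s\log p$.

Next, for all $\ell$ above some constant and all $a\in\RR$,
\begin{equation}\label{trunc}
E\{(v-a)^2\wedge\ell^2\mid x\}\geq E(v^2\mid x)-C/\ell .
\end{equation}
For $|a|\leq\ell/4$ this follows from $t^2\wedge\ell^2\geq t^2-|t|^3/\ell$ and $|v-a|^3\leq4|v|^3+\ell a^2$. For $|a|>\ell/4$ the left side is at least $(\ell/8)^2\Pr(|v|\leq\ell/8\mid x)$, which exceeds $E(v^2\mid x)$ for large $\ell$. Take $a=x^\T(\theta-\theta_0)$. With $\ell$ a large constant, (\ref{trunc}) gives Condition \ref{c1} (iv). With $\ell=L$, it turns (\ref{variance}) into the stated upper bound on $\sigma_n^2$.

If $\|\theta_0\|_0\leq s$, then $\|\theta_0\|_1\leq Cs^{1/2}\|x^\T\theta_0\|_{P,2}\leq Cs^{1/2}$, and (\ref{balance}) gives $|E(\hat wx^\T\theta_0)|\lel r_n$. Hence $J\leq f_\epsilon\|\hat w\|_{P,2}\|v\|_{P,2}+o(1)$, which yields the matching lower bound. \qed

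\subsection{Proof of Corollary \ref{cor2}}
Given $I_1\cup I_2$ and all regressors, the variables $2\varphi(\epsilon_i)$ in the main sample are independent random signs. Hence, with probability at least $1-\xi$,
\[
\max_j2N^{1/2}|U_{Nj}|/\{E_N(\hat w_j^2)\}^{1/2}\leq\hat c .
\]
By (\ref{bounded}), (\ref{crude}) and (\ref{expansion}), the left side differs from $\max_j|T_j(\alpha_j)|$ by $o_L(1)b_n^{-1}\leq(Lb_n)^{-1}$. This proves the coverage statement.

Hoeffding's inequality gives $\hat c\leq\{2\log(2p_1/\xi)\}^{1/2}$. So by (\ref{localize}), every $a\in\hat C_j$ has $|a-\alpha_j|\lel r_n$. Then (\ref{expansion}) and Step 4 give $J_j|a-\check\alpha_j|=|M_{Nj}(a)|+o_L(1)n^{-1/2}b_n^{-1}$. The inclusion follows, because $E_N(\hat w_j^2)/E(\hat w_j^2)=1+o_L(1)b_n^{-2}$ by (\ref{crude}) and (\ref{growth}). \qed

\section{Proof of Theorem \ref{th2}}

Write $f$ and $F$ for the density and distribution function of $\epsilon$. Put $\zeta=\hat\theta-\theta_0$, so that $\hat v=v-x^\T\zeta$, and let $r_d=(s_d\log p/n)^{1/2}$ and $J_0=f_\epsilon E(v^2)$. By Condition \ref{c1} (iv), $J_0\geq c$. Let $u_a$ be as in Appendix \ref{appB}. We work on the events of Lemma \ref{lem:pilot} and Condition \ref{c3}, and discard further events of vanishing probability as they arise.

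We have $E(dv)=E(\hat vv)=E(v^2)$ and $|f(u)-f_\epsilon|\leq C_1(|u|\wedge1)$. H\"older's inequality with exponents $2$, $3$ and $6$ therefore shows that, for every function $u$ of $z$,
\begin{equation}\label{slope}
|E\{f(u)d\hat v\}-J_0|+|E\{f(u)\hat v^2\}-J_0|\leq C\{E(|u|\wedge1)\}^{1/6}+C\|x^\T\zeta\|_{P,2}.
\end{equation}

\textit{Step} 1. We show that $|\tilde\alpha-\alpha_0|\lel r_d$. The function $\tilde M(a)=E\{\varphi(\epsilon-u_a)\hat v\}$ has derivative $-E\{f(u_a)d\hat v\}$, which by (\ref{slope}) is $-J_0+o(1)$ uniformly on $\hat\A$. Since $u_{\alpha_0}$ depends only on $x$ and $E(v\mid x)=0$, we have $|\tilde M(\alpha_0)|\leq\|x^\T\zeta\|_{P,2}\lel r_d$. By Lemma \ref{lem:max} (a), the average over $I_3$ differs from $\tilde M(a)$ by at most $Lm^{-1/2}\lel r_d$, uniformly in $a$. Hence $|\tilde M(\tilde\alpha)|\lel r_d$, and the claim follows.

\textit{Step} 2. We study $M(a)=E(\bar\varphi_a\hat v)$. Put
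\[
u_{t}^{*}=u_{\tilde\alpha}+x^\T\theta_t,\qquad u^*_{t,a}=u_t^*+(a-\tilde\alpha)\hat v,
\]
so that $\bar\varphi_a=m^{-1}\sum_t\varphi(\epsilon-u^*_{t,a})$. The elementary inequality $2\varphi(e-b)b\leq|e|-|e-b|$ gives $2E(g_{\theta_t}x^\T\theta_t)\leq\mathcal Q(u_{\tilde\alpha})-\mathcal Q(u_t^*)$. By (\ref{Q}) and Step 1, $\mathcal Q(u_{\tilde\alpha})=o_L(1)$. Lemma \ref{lem:rec} and (\ref{Q}) now yield
\begin{equation}\label{master2}
B\|E(\bar\varphi_{\tilde\alpha}x)\|_\infty+\frac cm\sum_{t=1}^mE\{(u_t^*)^2\wedge1\}\leq\frac CL .
\end{equation}
By (\ref{slope}), (\ref{master2}) and Jensen's inequality,
\[
M'(a)=-\frac1m\sum_tE\{f(u^*_{t,a})\hat v^2\}=-J_0+o(1)
\]
uniformly on $\hat\A$. Next, $u^*_{t,\alpha_0}=x^\T\{\hat\beta-\beta_0+\theta_t+(\tilde\alpha-\alpha_0)\hat\theta\}$ depends only on $x$. So $E(\bar\varphi_{\alpha_0}v)=0$, and $M(\alpha_0)=-E(\bar\varphi_{\alpha_0}x^\T\zeta)$. Also $|E(\bar\varphi_{\alpha_0}-\bar\varphi_{\tilde\alpha}\mid z)|\leq C_1|\tilde\alpha-\alpha_0||\hat v|$. Consequently
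\[
|M(\alpha_0)|\leq\|E(\bar\varphi_{\tilde\alpha}x)\|_\infty\|\zeta\|_1+C|\tilde\alpha-\alpha_0|\,\|x^\T\zeta\|_{P,2}\lel r_d^2\leq\delta_nn^{-1/2}.
\]

\textit{Step} 3. We pass to the main sample. Let $V_t=|u_t^*|+2L^{-2}|\hat v|$. For each $t$, the functions $\{\varphi(\epsilon-u^*_{t,a})-\varphi(\epsilon)\}\hat v$, $a\in\hat\A$, vanish unless $|\epsilon|\leq V_t$. They thus have the envelope $H_t=|\hat v|1\{|\epsilon|\leq V_t\}$, and
\[
E(H_t^2)\leq CE\{\hat v^2(V_t\wedge1)\}\leq C\{E(V_t\wedge1)\}^{1/3}+C\|x^\T\zeta\|^2_{P,2}.
\]
By Lemma \ref{lem:max} (a), Jensen's inequality and (\ref{master2}), conditionally on the three blocks,
\[
E\Big[\sup_{a\in\hat\A}\big|\GG[\{\bar\varphi_a-\varphi(\epsilon)\}\hat v]\big|\Big]\leq\frac Cm\sum_t\|H_t\|_{P,2}=o(1).
\]
Chebyshev's inequality gives $E_N\{\varphi(\epsilon)x^\T\zeta\}=o_P(n^{-1/2})$. With $U_N=E_N\{\varphi(\epsilon)v\}=O_P(n^{-1/2})$, we conclude that
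\[
E_N(\bar\varphi_a\hat v)=U_N-\{J_0+o(1)\}(a-\alpha_0)+o_P(n^{-1/2})
\]
uniformly on $\hat\A$. The right side is $o_P(n^{-1/2})$ at $a=\alpha_0+U_N/J_0$, which lies in $\hat\A$ with probability tending to one. It is therefore also $o_P(n^{-1/2})$ at the minimizer $\check\alpha$. Thus $\check\alpha-\alpha_0=U_N/J_0+o_P(n^{-1/2})$. Both assertions now follow from Lyapunov's theorem, $N/n\to1$ and $E_N(\hat v^2)=E(v^2)+o_P(1)$. \qed

\section{Proofs for Section 3}\label{appD}

\subsection{Proof of Theorem \ref{th4}}
The bound (\ref{upper}) is (\ref{rate}) with $p_1=1$, $\bar r=r_n$ and a constant $L$ so large that $C/L\leq\xi$.

We turn to (\ref{lower}). From here on, $c$ and $C$ depend only on $\kappa$. Let $\rho=c_0r_n\to0$, where the constant $c_0$ is chosen in Step 1. We shall construct a law $P_0$, and a law $P_S$ for each $S\subset\{1,\dots,p\}$ of size $s$, all in $\PP_n$. The value of $\alpha_0$ is the same under every $P_S$, and the likelihood ratios $\ell_S=dP_S/dP_0$ satisfy
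\begin{equation}\label{two}
|\alpha_0(P_S)-\alpha_0(P_0)|\geq c\rho^{1+\gamma},\qquad E_{P_0}(\ell_S\ell_{S'})\leq1+C\rho^2|S\cap S'|/s .
\end{equation}

\textit{Step} 1. We deduce (\ref{lower}) from (\ref{two}) by the second moment method for mixtures \cite{IS}. Take $s$ disjoint groups of $\lfloor p/s\rfloor$ indices, and let $S$ contain one uniformly chosen index from each. If $S'$ is an independent copy, then $|S\cap S'|$ is binomial with parameters $s$ and $1/\lfloor p/s\rfloor$. Let $\bar P$ be the average of the product measures $P_S^n$. Then
\[
1+\chi^2(\bar P,P_0^n)=E_{S,S'}\big[\{E_{P_0}(\ell_S\ell_{S'})\}^n\big]\leq\Big(1+\frac{e^{Cn\rho^2/s}}{\lfloor p/s\rfloor}\Big)^s\leq\exp\Big(\frac{2s^2}{p}\,p^{Cc_0^2}\Big).
\]
Since $s^2/p\leq p^{-\nu/(2+\nu)}$, the right side tends to one if $Cc_0^2<\nu/(2+\nu)$. The total variation distance between $\bar P$ and $P_0^n$ then tends to zero. So every estimator errs by at least $c\rho^{1+\gamma}/2$ with probability at least $1/2-o(1)$, under $P_0$ or under some $P_S$.

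For the term $n^{-1/2}$, let $z$ consist of independent random signs, and let $y=d\alpha_0+\epsilon$ with $\epsilon$ standard normal and independent of $z$. The sample distributions for $\alpha_0=0$ and $\alpha_0=2\xi n^{-1/2}$ are within $\xi$ in total variation, by Pinsker's inequality. Using for each $n$ the construction with the larger separation proves (\ref{lower}).

\textit{Step} 2. We construct $P_S$ for the class $\PP_n(\kappa)$. Let $d,x_1,\dots,x_p$ be independent random signs. Parts (ii)--(iv) of Condition \ref{c1} hold, since $r_n\leq\delta_n$. Put $u=s^{-1/2}\sum_{j\in S}x_j$. This variable is symmetric, with $E(u^2)=1$ and $E(u^4)\leq3$, and its even moments are at most those of the standard normal law. Hence
\begin{equation}\label{u}
E(u^21\{|u|\leq2\})\geq1/4,\qquad E(e^{\rho^2u^2})\leq1+C\rho^2 .
\end{equation}
Fix an even, infinitely differentiable function $\Lambda:\RR\to[0,1]$ that equals one on $[-1,1]$ and vanishes outside $[-2,2]$. Let $h=2\rho^{\gamma/\kappa}$, so that $2\rho\leq h\to0$. Define $G(t,u)=h^{1+\kappa}G_1(t/h)G_2(u)$, where
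\[
\begin{array}{lll}
G_1(t)=t\Lambda(t),&G_2(u)=u1\{|u|\leq2\}&\text{if }\kappa\geq1/2,\\[2pt]
G_1(t)=t^2\Lambda(t),&G_2(u)=1\{|\rho u|\leq1\}&\text{if }\kappa<1/2 .
\end{array}
\]
Put $D(u)=G(\rho u,u)$. In both cases $G(0,u)=0$, $G(-t,-u)=G(t,u)$, and $G(\cdot,u)=0$ when $|\rho u|>1$. In both cases, too, $\tfrac12h^\kappa\rho u^21\{|u|\leq2\}\leq D(u)\leq8h^\kappa\rho$. By (\ref{u}),
\begin{equation}\label{D}
0\leq D(u)\leq C\rho^{1+\gamma},\qquad E\{D(u)\}\geq c\rho^{1+\gamma},\qquad h^{2\kappa+1}\var\{G_2(u)\}\leq C\rho^2 .
\end{equation}
For $\kappa\geq1/2$ the last bound holds because $h^{2\kappa+1}=2^{2\kappa+1}\rho^2$. For $\kappa<1/2$ it holds because $\Pr(|\rho u|>1)\leq\rho^2$.

Under $P_S$, let $y$ given $z$ have the distribution function
\begin{equation}\label{FS}
F^*(t\mid d,u)=\Phi(t-\rho u)+d\{G(t,u)-D(u)\Lambda(t)\}.
\end{equation}
The term in braces vanishes unless $|t|\leq2$ and $|\rho u|\leq1$. Its derivative in $t$ is
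\[
h^\kappa G_1'(t/h)G_2(u)-D(u)\Lambda'(t).
\]
This derivative is $O(\rho^\gamma)$ uniformly, and by scaling its H\"older norm $|\cdot|_\kappa$ is at most $C$. So for large $n$, (\ref{FS}) is a distribution function, and its density satisfies
\begin{equation}\label{density}
f^*(t\mid d,u)\geq\phi(t-\rho u)/2,\qquad|f^*(\cdot\mid d,u)|_\kappa\leq C .
\end{equation}
At $t=\rho u$ the term in braces equals $D(u)\{1-\Lambda(\rho u)\}=0$. The conditional median of $y$ is therefore exactly $\rho u$. Thus $P_S\in\PP_n(\kappa)$, with $\alpha_0=0$ and $\beta_{0j}=\rho s^{-1/2}1\{j\in S\}$.

\textit{Step} 3. We construct $P_0$. Keep the same design, and let $y$ given $z$ have the distribution function $\bar F(t\mid d)=E_u\{F^*(t\mid d,u)\}$, where $E_u$ averages over $u$. This function does not depend on $S$. By (\ref{density}), its density has H\"older norm at most $C$, and by Jensen's inequality
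\begin{equation}\label{barf}
\bar F'(t\mid d)\geq\tfrac12\phi(t)e^{-\rho^2/2}.
\end{equation}
Since $u$ is symmetric and $G(0,u)=0$,
\[
\bar F(0\mid1)=1/2-E\{D(u)\}.
\]
The density is bounded above, and bounded below near zero. So (\ref{D}) shows that the median $\alpha^*$ of $\bar F(\cdot\mid1)$ satisfies $c\rho^{1+\gamma}\leq\alpha^*\leq C\rho^{1+\gamma}$.

From (\ref{FS}) we have $F^*(-t\mid-d,-u)=1-F^*(t\mid d,u)$, so the median of $\bar F(\cdot\mid-1)$ is $-\alpha^*$. The conditional median of $y$ under $P_0$ is therefore $d\alpha^*$. Thus $P_0\in\PP_n(\kappa)$, with $\alpha_0=\alpha^*$ and $\beta_0=0$. This proves the first part of (\ref{two}).

\textit{Step} 4. We prove the second part of (\ref{two}). Here $\ell_S=f^*(y\mid d,u)/\bar F'(y\mid d)$. Recall that $\int\{\phi(t-a)-\phi(t)\}^2/\phi(t)\,dt=e^{a^2}-1$. By (\ref{barf}), (\ref{u}) and (\ref{D}),
\begin{align*}
E_{P_0}\{(\ell_S-1)^2\}&\leq C\max_{d=\pm1}\int\frac{\var_u\{f^*(t\mid d,u)\}}{\phi(t)}\,dt\\
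&\leq C\big[E(e^{\rho^2u^2})-1+h^{2\kappa+1}\var\{G_2(u)\}+E\{D^2(u)\}\big]\leq C\rho^2 .
\end{align*}
The dependence on the overlap follows as in the maximal correlation inequality of \cite{DKS}. Under $P_0$ the controls are independent of $(y,d)$. For fixed $(y,d)$, the variable $\ell_S-1$ is a symmetric function of $(x_j)_{j\in S}$ with mean zero. It therefore has an expansion
\[
\ell_S-1=\sum_{\emptyset\neq U\subset S}a_{|U|}(y,d)\prod_{j\in U}x_j,
\]
in which the coefficients $a_1,\dots,a_s$ do not depend on $S$. The products are orthonormal. With $o=|S\cap S'|$, we have $\binom oi\leq(o/s)\binom si$ for $i\geq1$. Hence
\[
E_{P_0}(\ell_S\ell_{S'})-1=\sum_{i\geq1}\binom oiE_{P_0}(a_i^2)\leq\frac os\,E_{P_0}\{(\ell_S-1)^2\}\leq C\rho^2\frac os .
\]

\textit{Step} 5. For $\Phom$ we use a Gaussian construction of the kind in \cite{RSZZ,CG}. Under $P_0$ let $(y,d,x^\T)^\T$ be standard normal, so that $\alpha_0=0$. Let $\theta_S\in\RR^p$ have entries $\rho s^{-1/2}1\{j\in S\}$. Put $\iota=(1,1,0,\dots,0)^\T$, $\vartheta_S=(0,0,\theta_S^\T)^\T$ and $\Gamma_S=\iota\vartheta_S^\T+\vartheta_S\iota^\T$, and let $P_S=N(0,I+\Gamma_S)$.

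Under $P_S$, the variables $y-x^\T\theta_S$ and $d-x^\T\theta_S$ are independent of $x$, with variances $1-\rho^2$ and covariance $-\rho^2$. So (\ref{model}) and (\ref{aux}) hold with
\[
\alpha_0=-\rho^2/(1-\rho^2),\qquad\beta_0=(1-\alpha_0)\theta_S,\qquad\theta_0=\theta_S,
\]
and $\epsilon$ is normal with variance $1+o(1)$, independent of $z$. As $\log p\leq n$ and $r_n\leq\delta_n$, all these laws belong to $\Phom$. Finally, a Gaussian integral gives
\[
E_{P_0}(\ell_S\ell_{S'})=\det(I-\Gamma_S\Gamma_{S'})^{-1/2}=(1-2\rho^2|S\cap S'|/s)^{-1}.
\]
This verifies (\ref{two}) with $\gamma=1$ and completes the proof. \qed

\subsection{Proof of Corollary \ref{cor3}}
The proof of (\ref{upper}) did not use $p\geq s^{2+\nu}$. If $s\log p=O\{n^{\gamma/(1+\gamma)}\}$, then $R_n=O(n^{-1/2})$, and $[\check\alpha\pm CR_n]$ is an interval of the required kind.

Otherwise $s\log p/n^{\gamma/(1+\gamma)}\to\infty$ along a subsequence. Since $p\to\infty$, the same is true with $s$ replaced by $s'=s\wedge\lfloor n^{\gamma/(1+\gamma)}\rfloor$. Moreover $p\geq(s')^{2+\nu}$. Carry out the constructions above with $s'$ in place of $s$. The resulting laws still belong to $\PP_n$, because their designs satisfy Condition \ref{c1} (iii) for all vectors. By Step 1, along the subsequence, the midpoint of any interval has an error of larger order than $n^{-1/2}$ with worst-case probability at least $1/2-o(1)$. Intervals of length $O(n^{-1/2})$ therefore cannot have asymptotic coverage $1-\xi>1/2$. \qed

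\begin{thebibliography}{99}

\bibitem{BZ} P. C. Bellec and C.-H. Zhang. De-biasing the lasso with degrees-of-freedom adjustment. \emph{Bernoulli}, 28:713--743, 2022.

\bibitem{BC} A. Belloni and V. Chernozhukov. $\ell_1$-penalized quantile regression in high-dimensional sparse models. \emph{Ann. Statist.}, 39:82--130, 2011.

\bibitem{BCK15} A. Belloni, V. Chernozhukov, and K. Kato. Uniform post-selection inference for least absolute deviation regression and other Z-estimation problems. \emph{Biometrika}, 102:77--94, 2015. arXiv:1304.0282.

\bibitem{BCK19} A. Belloni, V. Chernozhukov, and K. Kato. Valid post-selection inference in high-dimensional approximately sparse quantile regression models. \emph{J. Amer. Statist. Assoc.}, 114:749--758, 2019.

\bibitem{BRT} P. J. Bickel, Y. Ritov, and A. B. Tsybakov. Simultaneous analysis of Lasso and Dantzig selector. \emph{Ann. Statist.}, 37:1705--1732, 2009.

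\bibitem{BCNZ} J. Bradic, V. Chernozhukov, W. K. Newey, and Y. Zhu. Minimax semiparametric learning with approximate sparsity. arXiv:1912.12213.

\bibitem{BK} J. Bradic and M. Kolar. Uniform inference for high-dimensional quantile regression: linear functionals and regression rank scores. arXiv:1702.06209.

\bibitem{BWZ} J. Bradic, S. Wager, and Y. Zhu. Sparsity double robust inference of average treatment effects. arXiv:1905.00744.

\bibitem{CG} T. T. Cai and Z. Guo. Confidence intervals for high-dimensional linear regression: minimax rates and adaptivity. \emph{Ann. Statist.}, 45:615--646, 2017.

\bibitem{CCG} N. Cesa-Bianchi, A. Conconi, and C. Gentile. On the generalization ability of on-line learning algorithms. \emph{IEEE Trans. Inform. Theory}, 50:2050--2057, 2004.

\bibitem{DML} V. Chernozhukov, D. Chetverikov, M. Demirer, E. Duflo, C. Hansen, W. Newey, and J. Robins. Double/debiased machine learning for treatment and structural parameters. \emph{Econom. J.}, 21:C1--C68, 2018.

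\bibitem{CCK} V. Chernozhukov, D. Chetverikov, and K. Kato. Gaussian approximation of suprema of empirical processes. \emph{Ann. Statist.}, 42:1564--1597, 2014.

\bibitem{DKS} A. Dembo, A. Kagan, and L. A. Shepp. Remarks on the maximum correlation coefficient. \emph{Bernoulli}, 7:343--350, 2001.

\bibitem{DMST} Y. Deshpande, L. Mackey, V. Syrgkanis, and M. Taddy. Accurate inference for adaptive linear models. In \emph{Proc. 35th Int. Conf. Machine Learning}, 2018.

\bibitem{GW} A. Giessing and J. Wang. Debiased inference on heterogeneous quantile treatment effects with regression rank scores. \emph{J. R. Stat. Soc. Ser. B}, 85:1561--1588, 2023.

\bibitem{GJNPR} V. Gupta, C. Jung, G. Noarov, M. M. Pai, and A. Roth. Online multivalid learning: means, moments, and prediction intervals. In \emph{Innovations in Theoretical Computer Science}, 2022.

\bibitem{HKRR} U. H\'ebert-Johnson, M. P. Kim, O. Reingold, and G. N. Rothblum. Multicalibration: calibration for the (computationally-identifiable) masses. In \emph{Proc. 35th Int. Conf. Machine Learning}, 2018.

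\bibitem{IS} Yu. I. Ingster and I. A. Suslina. \emph{Nonparametric Goodness-of-Fit Testing Under Gaussian Models}. Springer, 2003.

\bibitem{JM14} A. Javanmard and A. Montanari. Confidence intervals and hypothesis testing for high-dimensional regression. \emph{J. Mach. Learn. Res.}, 15:2869--2909, 2014.

\bibitem{JM18} A. Javanmard and A. Montanari. Debiasing the lasso: optimal sample size for Gaussian designs. \emph{Ann. Statist.}, 46:2593--2622, 2018.

\bibitem{KW} J. Kivinen and M. K. Warmuth. Exponentiated gradient versus gradient descent for linear predictors. \emph{Inform. and Comput.}, 132:1--63, 1997.

\bibitem{NP} W. K. Newey and J. L. Powell. Efficient estimation of linear and type I censored regression models under conditional quantile restrictions. \emph{Econometric Theory}, 6:295--317, 1990.

\bibitem{Powell} J. L. Powell. Censored regression quantiles. \emph{J. Econometrics}, 32:143--155, 1986.

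\bibitem{RSZZ} Z. Ren, T. Sun, C.-H. Zhang, and H. H. Zhou. Asymptotic normality and optimalities in estimation of large Gaussian graphical models. \emph{Ann. Statist.}, 43:991--1026, 2015.

\bibitem{RZ} M. Rudelson and S. Zhou. Reconstruction from anisotropic random measurements. \emph{IEEE Trans. Inform. Theory}, 59:3434--3447, 2013.

\bibitem{SX} J. Sun and Y. Xia. Minimax rate-optimal inference for individualized quantile treatment effects in high-dimensional models. arXiv:2503.18523.

\bibitem{vdG} S. A. van de Geer. High-dimensional generalized linear models and the lasso. \emph{Ann. Statist.}, 36:614--645, 2008.

\bibitem{vdVW} A. W. van der Vaart and J. A. Wellner. \emph{Weak Convergence and Empirical Processes}. Springer, 1996.

\bibitem{YWZ} Y. Yan, X. Wang, and R. Zhang. Confidence intervals and hypothesis testing for high-dimensional quantile regression: convolution smoothing and debiasing. \emph{J. Mach. Learn. Res.}, 24(245):1--49, 2023.

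\bibitem{ZZ} C.-H. Zhang and S. S. Zhang. Confidence intervals for low dimensional parameters in high dimensional linear models. \emph{J. R. Stat. Soc. Ser. B}, 76:217--242, 2014.

\bibitem{ZKL} T. Zhao, M. Kolar, and H. Liu. A general framework for robust testing and confidence regions in high-dimensional quantile regression. arXiv:1412.8724.

\end{thebibliography}

\end{document}
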